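\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\D}{\mathcal D}
\newcommand{\tO}{\widetilde O}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}

\title[The optimal exponent in Gel'fand's boundary problem]{The optimal logarithmic exponent in Gel'fand's inverse boundary problem under Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how accurately a compact Riemannian manifold is determined by its Neumann eigenvalues and the boundary values of its eigenfunctions, when the first $1/\delta$ of them are known with error $\delta$. We assume bounds on the Ricci curvature and $k\geqslant0$ of its derivatives, on the boundary geometry, the diameter and the injectivity radius. We show that the worst possible Gromov--Hausdorff error is $|\log\delta|^{-(k+2)+o(1)}$. For $k=0$ this gives a rate in the class of Anderson, Katsuda, Kurylev, Lassas and Taylor. In the class of Burago, Ivanov, Lassas and Lu it replaces a double logarithm by $|\log\delta|^{-7+o(1)}$. Examples in every dimension show that the exponents are optimal. In particular, H\"older stability fails even with data on the whole boundary.
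\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\geqslant2$ with nonempty boundary. Let $0=\lambda_1<\lambda_2\leqslant\cdots$ be its Neumann eigenvalues, and let $\varphi_j$ be real orthonormal eigenfunctions. Gel'fand's inverse boundary problem \cite{G} is to recover $(M,g)$ from $\partial M$, the numbers $\lambda_j$ and the traces $\varphi_j|_{\partial M}$. Uniqueness was proved by Belishev and Kurylev \cite{BK}, using the boundary control method \cite{Bel} and Tataru's unique continuation theorem \cite{T}.

Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT} showed that the manifold depends continuously on the data under Ricci curvature bounds. Their compactness argument gives no rate, and neither does the extension to closed noncollapsed manifolds by Honda and Lu \cite{HL}. The work closest to ours is that of Burago, Ivanov, Lassas and Lu \cite{BILL}. They bound five derivatives of the curvature tensor and four derivatives of the second fundamental form, and obtain the modulus $C_1(\log|\log\delta|)^{-C_2}$. They leave its optimality open. Double logarithms also appear for closed manifolds \cite{BKL,Lu}. They come from the cost of quantitative unique continuation \cite{BKL2,LL} near the edge of its optimal domain, see \cite{FO}. Lu \cite{Lu} asks, for closed manifolds, whether a rate exists under Ricci bounds alone.

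H\"older estimates hold for generic simple metrics \cite{SU}. Exponential instability is known for related problems \cite{Man,KRS,BLOS}, but we know of no such result for spectral data on the whole boundary. Every point is then reached by a geodesic from the boundary, and the eigenvalues also record waves that never reach it.

For an integer $k\geqslant0$, let $\mathcal R^k_n(D,K,i_0)$ be the class of manifolds as above with
\begin{equation}\label{class}
\begin{gathered}
\operatorname{diam}(M)\leqslant D,\qquad \operatorname{inj}(M)\geqslant i_0,\qquad |\nabla^i\Ric_M|\leqslant K\quad(0\leqslant i\leqslant k),\\
|\Ric_{\partial M}|\leqslant K,\qquad \|\text{mean curvature of }\partial M\|_{C^{0,1}}\leqslant K.
\end{gathered}
\end{equation}
As in \cite{AKKLT,BILL}, the bound on $\operatorname{inj}(M)$ covers the interior injectivity radius, that of $\partial M$, and the width of the normal collar. For $k=0$ this is the class of \cite{AKKLT}. The class $\mathcal M_n(D,K_1,K_2,i_0,r_0)$ of \cite{BILL} is contained in one with $k=5$.

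\begin{definition}
Let $M_1,M_2$ have boundaries identified by an isometry. Write $\omega_j=\sqrt{\lambda_j}$, and mark the spectral data of $M_2$ with a tilde. The data are \emph{$(J,\delta)$-close} if, for some choice of eigenfunctions,
\[
|\omega_j-\tilde\omega_j|\leqslant\delta,\qquad \|\varphi_j-\tilde\varphi_j\|_{L^2(\partial M)}\leqslant\delta\qquad(j\leqslant J).
\]
They are \emph{$\delta$-close}, in the sense of \cite{BILL}, if these inequalities hold strictly for $j\leqslant1/\delta$ with the $C^2(\partial M)$-norm in place of the $L^2$-norm.
\end{definition}

\begin{mainthm}\label{upper}
For every $\eta>0$ there is $C=C(n,k,D,K,i_0,\eta)$ with the following property. If $M_1,M_2\in\mathcal R^k_n(D,K,i_0)$ have $(J,\delta)$-close data, where $J\geqslant1$ and $0<\delta\leqslant1/2$, then
\[
d_{GH}(M_1,M_2)\leqslant C\Big(|\log\delta|^{-(k+2)}+J^{-\frac1{2n}}\Big)^{1-\eta}.
\]
If $\delta$ and $1/J$ are small enough, then $M_1$ and $M_2$ are diffeomorphic.
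\end{mainthm}

Thus $|\log\delta|^{2n(k+2)}$ eigenpairs already give the full accuracy, and exact data give a polynomial rate in $J$. The exponent $k+2$ cannot be raised, even with $1/\delta$ eigenpairs.

\begin{mainthm}\label{lower}
For $n\geqslant2$ and $k\geqslant0$ there are $D,K,i_0$ such that, for every $\eta>0$ and all sufficiently small $\delta$, some $M_1,M_2\in\mathcal R^k_n(D,K,i_0)$ have $\delta$-close data and
\[
d_{GH}(M_1,M_2)\geqslant|\log\delta|^{-(k+2)-\eta}.
\]
These manifolds are orientable and have totally geodesic boundary. Their curvature tensors and first $k$ derivatives are bounded by $K$, and points at distance less than $i_0$ are joined by a unique shortest path.
\end{mainthm}

\begin{maincor}
In $\mathcal M_n(D,K_1,K_2,i_0,r_0)$, the supremum of $d_{GH}(M_1,M_2)$ over pairs with $\delta$-close data is at most $|\log\delta|^{-7+o(1)}$. It equals $|\log\delta|^{-7+o(1)}$ if $D,K_1,K_2$ are large enough and $i_0,r_0$ are small enough.
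\end{maincor}

\begin{remark}
We do not decide whether one can take $\eta=0$. Given noisy data of $M$, any manifold of the class that fits the data approximates $M$ within the bound of Theorem \ref{upper}, and so does a fine finite net in it. This yields a finite metric space as in \cite[Theorem 1]{BILL}, but by selection and not by an explicit algorithm.
\end{remark}

The proof of Theorem \ref{upper} studies the operator sending $\varphi_j$ to $\tilde\varphi_j$. We first prove a unique continuation estimate that reaches the light cone. It combines the classical transformation operators for Sturm--Liouville equations \cite{Mar} with an energy multiplier of Morawetz type, and it needs only a log-Lipschitz bound on $\partial g$. It shows that the operator moves points by about $1/|\log\delta|$ at most. The higher moments of its kernel then solve approximate Killing tensor equations. Killing tensors that vanish on the boundary vanish identically (see \cite{DS}), and a quantitative form of this fact produces the exponent $k+2$. Our bi-Lipschitz estimate for distance functions follows an idea of Ivanov \cite{Iv}, also used in \cite{Lu}.

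For Theorem \ref{lower} we hide the phase of a fine oblique corrugation between two necks. At high frequencies the argument is a form of exponentially accurate averaging \cite{N}. We separate eigenvalues by spectral averaging, as in \cite{SW}.

Section \ref{pre} fixes notation, and Section \ref{uc} proves the unique continuation estimate. Sections \ref{kernel} and \ref{moments} prove Theorem \ref{upper}. Section \ref{opt} proves Theorem \ref{lower}. The proofs of three technical lemmas are postponed to Section \ref{tech}.

\section{Preliminaries}\label{pre}

\subsection{Bounded geometry}
Put $m=k+2$ and assume $D\geqslant1$. The \emph{depth} of a point is its distance to the boundary. We use the harmonic radius estimate of \cite[Sections 2--3]{AKKLT}. It states that a neighborhood of uniform radius of each point lies in a harmonic chart in which $g$ is uniformly positive and bounded in the Zygmund class $C^2_*$. The chart is a ball, or a half-ball with $\partial M=\{x^n=0\}$. Hence
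\begin{equation}\label{loglip}
|g|+|g^{-1}|+|\partial g|\leqslant C,\qquad |\partial g(x)-\partial g(x')|\leqslant C|x-x'|\log\big(2+|x-x'|^{-1}\big).
\end{equation}
The transformation law of Christoffel symbols bounds the transition maps in $C^2$.

To work \emph{at scale} $s\leqslant1$ means to replace $g$ by $s^{-2}g$ and to dilate the coordinates. The bounds \eqref{loglip} persist. At any scale, on balls of depth at least a fixed constant, interior estimates for the Ricci equation give
\begin{equation}\label{interior}
\|g\|_{C^{m-1,\alpha}}\leqslant C_\alpha\qquad\text{for all }\alpha<1.
\end{equation}
The transition maps are bounded in $C^{m,\alpha}$ there. Local elliptic estimates give
\begin{equation}\label{weyl}
\sum_{\omega_j\leqslant\tau}\varphi_j(x)^2\leqslant C\tau^n\quad(\tau\geqslant1),\qquad \|\varphi_j\|_{C^{2,1/2}}\leqslant C(1+\omega_j)^C.
\end{equation}
On interior balls the second bound holds in $C^{m,1/2}$.

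\subsection{Notations}
In Sections \ref{uc}--\ref{moments} we fix $0<\eta<1/10$ and put
\[
\Lambda=c_*\min\big\{|\log\delta|,J^{\frac1{2mn}}\big\},\quad \kappa=\sqrt{\log\Lambda},\quad h=\Lambda^{-1+\eta/2},\quad H=\Lambda^{-1+\eta},\quad d_0=\Lambda^{1-2m}.
\]
We may assume that $\Lambda$ is large. We use only scales $s\in[d_0/2,1]$, so diameters and volumes are at most $\Lambda^C$. Choose $c_*$ small. By \eqref{weyl} and interpolation, at each of these scales every index with $\min(\omega_j,\tilde\omega_j)\leqslant3\Lambda$ satisfies $j\leqslant J$ and
\begin{equation}\label{data}
|\omega_j-\tilde\omega_j|+\|\varphi_j-\tilde\varphi_j\|_{C^1(\partial M)}\leqslant e^{-10D\Lambda}.
\end{equation}

We write $A\lesssim B$, or $A=\tO(B)$, if $|A|\leqslant C_\epsilon\Lambda^\epsilon B$ for every $\epsilon>0$. For example, $e^{C\kappa}\lesssim1$. A quantity is \emph{negligible} if it is $O(\Lambda^{-N})$ for every $N$. Constants may depend on the class and on $\eta$.

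\subsection{Boundary distance functions}
Fix a scale. Call $\theta\in C^2(\partial M)$ \emph{admissible} if $|\theta|+|\nabla\theta|+|\nabla^2\theta|\leqslant c_0$. We take $c_0<1$ so small that admissible functions are $\frac1{10}$-Lipschitz for the distance of $M$. Put
\[
R^\theta(y)=\min_{z\in\partial M}\big(\theta(z)+d(z,y)\big).
\]
A \emph{$\theta$-ray} to $y$ is a unit speed shortest path $\gamma$ from a minimizer $z$ to $y$. Since $\theta(z)+t\leqslant\theta(z')+d(z',\gamma(t))$ for all $z'\in\partial M$, we have
\begin{equation}\label{ray}
\tfrac9{11}t\leqslant d(\gamma(t),\partial M)\leqslant t.
\end{equation}
So $\gamma$ is a geodesic that never returns to the boundary. By the first variation formula, the tangential part of $\dot\gamma(0)$ is $\nabla\theta(z)$.

For $x,y$ in the disjoint union of $M_1$ and $M_2$, set
\[
\D(x,y)=\sup_{\theta\text{ admissible}}|R^\theta(x)-R^\theta(y)|.
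\]
This is a pseudometric. It is at least the difference of the depths, and on each $M_i$ it is at most the distance $d_i$. Let $\mathcal V(y)$ be the set of terminal velocities of $\theta$-rays to $y$ for which $2\theta$ is admissible.

\begin{lemma}\label{geom}
Let $y\in M$ have depth in $[1/10,10D]$.
\begin{enumerate}[(1)]
\item Every homogeneous polynomial $P$ of fixed degree on $T_yM$ satisfies $\max_{|v|=1}|P|\lesssim\sup_{\mathcal V(y)}|P|$.
\item If $y'\in M$ and $\D(y,y')\leqslant\sigma$, where $\Lambda^{-1}\leqslant\sigma\leqslant\Lambda^{-1/4}$, then $d(y,y')\lesssim\sigma$.
\end{enumerate}
\end{lemma}

\section{Stability of the unique continuation}\label{uc}

The property that we propagate is that of having only high frequencies on a time interval. For a continuous function $v$ on a compact interval $I$, define
\[
[v]_{I,\nu}=\sup\Big\{\Big|\int v\,df\Big|:\ f\text{ a complex measure on }I,\ |\hat f(\tau)|\leqslant1\text{ for real }|\tau|\geqslant\nu\Big\},
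\]
where $\hat f(\tau)=\int e^{i\tau t}df(t)$. This seminorm does not increase when $I$ or $\nu$ decreases. Write $I_T=[-T,T]$. Conditions on $I_T$ are void for $T\leqslant0$.

\begin{lemma}\label{semi}
\begin{enumerate}[(1)]
\item If $|\tau|\geqslant\nu$, then $[e^{i\tau t}]_{I,\nu}\leqslant1$. For all real $\tau,\tau'$,
\[
[e^{i\tau t}]_{I_T,\nu}\leqslant e^{\nu T},\qquad [e^{i\tau t}-e^{i\tau't}]_{I_T,\nu}\leqslant Te^{\nu T}|\tau-\tau'|.
\]
\item Let $r\leqslant1$ and $r\leqslant T\leqslant10D$. If $[v]_{I,\nu}\leqslant B$ for every $I\subset I_T$ of length $2r$, then $[v]_{I_T,c\nu r}\leqslant CB/r$.
\end{enumerate}
\end{lemma}

A \emph{wave of size $B$} is a sum
\[
u(x,t)=\sum_{\omega_j\leqslant2\Lambda}\sum_\pm c_j^\pm e^{\pm i\omega_jt}\varphi_j(x),\qquad \sum|c_j^\pm|(1+\omega_j)\|\varphi_j\|_{C^1}\leqslant B.
\]
We write $[u]_{x,T,\nu}=[u(x,\cdot)]_{I_T,\nu}+[\nabla u(x,\cdot)]_{I_T,\nu}$.

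\begin{prop}\label{UC}
Let $\theta$ be admissible, let $T\leqslant8D$, and let $u$ be a wave of size $B$. Suppose that $[u]_{z,T-\theta(z),\Lambda}\leqslant B$ for all $z\in\partial M$. Then, for all $y\in M$,
\[
[u]_{y,\,T-R^\theta(y)-1/\Lambda,\,\nu}\leqslant e^{\kappa^4}B,\qquad\text{where }\nu=\Lambda e^{-\kappa^{7/4}}.
\]
\end{prop}

\subsection{The estimate in one cone}
Work in a chart. If it is a half-ball, extend $g$ across $x^n=0$ by a $C^1$ reflection, which preserves \eqref{loglip}. Let $\ell=\Lambda^{-C_0}$, with $C_0$ large. Mollifying at scale $\ell^2$ gives a smooth metric $\hat g$ with
\[
\|g-\hat g\|_{C^1}\leqslant\ell,\qquad|\partial^2\hat g|\leqslant C\kappa^2.
\]
Let $\varrho$ be the $\hat g$-distance from a point $p$ well inside the extended chart.

\begin{lemma}\label{cone}
Let $\kappa^{-3/2}\leqslant r\leqslant10\kappa^{-3/2}$, $r\leqslant R\leqslant4r$ and $\Lambda^{1/2}\leqslant\nu\leqslant\Lambda$. Put
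\[
\rho=R-\max(\varrho,r),\qquad O=\{x\in M:\varrho<R\},\qquad\Sigma=\{x\in O:\varrho\leqslant r\text{ or }x\in\partial M\}.
\]
If a wave $u$ of size $B$ satisfies $[u]_{x,\rho(x),\nu}\leqslant B$ on $\Sigma$, then $[u]_{x,\rho(x),c\nu}\leqslant\Lambda^CB$ on $O$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$, and normalize $B=1$. Now $\Lambda^{1/3}\leqslant\nu\leqslant\Lambda$ and $|\partial\hat g|+|\partial^2\hat g|\leqslant C/\kappa$. So $\varrho$ is smooth for $0<\varrho\leqslant5$. The exponents of $\Lambda$ below do not depend on $C_0$.

\smallskip\noindent\emph{Step 1: adding a potential.} Put $\vartheta=\kappa^{-2}$, so that $\Lambda^\vartheta=e$, and let
\[
\mu(t)=c_1\nu^2(|t|+1/\Lambda)^{2\vartheta}e^{4C_1|t|}.
\]
The constant $C_1$ is fixed in Step 3. Then $c_1$ is chosen so that $c\nu^2\leqslant\mu\leqslant\nu^2/2$ on $[-4,4]$. Let $E(t,\tau)$ solve $E''+\tau^2E=\mu E$ with $E(0)=1$ and $E'(0)=i\tau$. By \cite[Section 1.2]{Mar}, there is a continuous kernel $\mathcal K$, independent of $\tau$, such that
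\[
E(t,\tau)=\mathcal T(e^{i\tau\cdot})(t),\qquad \mathcal Tv(t)=v(t)+\int_{-t}^t\mathcal K(t,t')v(t')\,dt'.
\]
The Volterra operator $\mathcal T$ is injective on each symmetric interval.

Set $w(x,\cdot)=\mathcal Tu(x,\cdot)$. Then $w_{tt}=\Delta_gw+\mu w$, with the Neumann condition. The quantity $|E'|^2+(\tau^2-\mu)|E|^2$ decreases with $|t|$, so $|E|\leqslant2$ when $|\tau|\geqslant\nu$. The hypothesis therefore gives
\begin{equation}\label{onSigma}
|w|+|\nabla w|\leqslant C\qquad(x\in\Sigma,\ |t|\leqslant\rho(x)).
\end{equation}
We shall bound $A=1+\sup\{|w|:x\in O,\ 0\leqslant t\leqslant\rho(x)\}$. Negative times are symmetric.

\smallskip\noindent\emph{Step 2: from integral to pointwise bounds.} From $t\geqslant0$, the function $w$ extends holomorphically to $\{\operatorname{Re}t>-1/\Lambda,\ |t|<9\}$, with $|w|\leqslant Ce^{C\Lambda|t|}$. In particular $|w|\leqslant C$ for $|t|\leqslant2/\Lambda$.

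Let $1/\Lambda\leqslant t_0\leqslant\rho(x)$, and consider the disc $|t-t_0|<t_0$ slit along $[0,t_0]$. At distance $\sigma$ from $t_0$, the harmonic measure of the circle is at most $C\sqrt{\sigma/t_0}$. By the two-constants theorem, $|w(x,t)|\leqslant C(1+\sup_{[0,\rho(x)]}|w(x,\cdot)|)$ for complex $t$ within $O(\Lambda^{-2})$ of $[0,\rho(x)]$. Together with \eqref{onSigma} and Cauchy's estimate, this gives $|w_t|\leqslant C\Lambda^2$ over $\Sigma$.

In the variables $(x,\operatorname{Im}t)$ the equation for $w$ is elliptic. Schauder estimates at scale $\Lambda^{-2}$, up to the Neumann boundary, give
\begin{equation}\label{schauder}
|\partial^iw|\leqslant C\Lambda^{2i}A\qquad(i\leqslant2)
\end{equation}
within distance $\Lambda^{-2}$ of $\{x\in O,\ 0\leqslant t\leqslant\rho\}$.

Suppose that $A$ exceeds a large constant, and choose $(x_0,t_0)$ in this set with $|w|\geqslant A/2$. Then $t_0\geqslant2/\Lambda$. With $\sigma=c\Lambda^{-2}$, we have $|w|\geqslant A/4$ when $x$ is $\sigma$-close to $x_0$ and $t_0-3\sigma\leqslant t\leqslant t_0-2\sigma$. At these points $\rho-t\geqslant\sigma$, so \eqref{onSigma} excludes $x\in\Sigma$. Hence, with $\mathcal C=\{x\in O\setminus\Sigma,\ 0<t<\rho\}$,
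\begin{equation}\label{revH}
A^2\leqslant C+\Lambda^C\iint_{\mathcal C}(\rho-t)^\vartheta\rho\,|w|^2.
\end{equation}

\smallskip\noindent\emph{Step 3: the multiplier.} Use the metric $\hat g$ and the measure $\varrho^{1-n}dV_{\hat g}$. Let $\div$ be the corresponding divergence and $\mathcal L=\div\nabla$. On $O\setminus\Sigma$ we have $|\nabla\rho|=1$. Hessian comparison gives $|\nabla^2\rho|\leqslant C$ and $|\mathcal L\rho|\leqslant C/\kappa$. Let $v$ be the real or imaginary part of $\varrho^{(n-1)/2}w$. By \eqref{schauder},
\[
v_{tt}-\mathcal Lv-\mu v=F,\qquad|F|\leqslant C|v|+\ell\Lambda^CA.
\]
Write $v_\rho=\langle\nabla\rho,\nabla v\rangle$ and $\nabla'v=\nabla v-v_\rho\nabla\rho$, and set
\begin{gather*}
a=\rho+t,\quad b=\rho-t,\quad P=v_t+v_\rho,\quad Q=v_t-v_\rho,\quad G=|\nabla'v|^2-\mu v^2,\\
e=\rho(v_t^2+|\nabla v|^2-\mu v^2)+2tv_tv_\rho,\qquad Z=(aP+bQ)\nabla v-t(G-PQ)\nabla\rho.
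\end{gather*}
Direct differentiation gives
\[
\div Z-e_t=\rho\mu'v^2+2t\nabla^2\rho(\nabla'v,\nabla'v)-t\mathcal L\rho\,(G-PQ)-F(aP+bQ).
\]
Moreover $e+\langle Z,\nabla\rho\rangle=aP^2+bG$ and $e-\langle Z,\nabla\rho\rangle=bQ^2+aG$. With the weight $W=b^\vartheta e^{-C_1a}$ we obtain
\[
\frac{\div(WZ)-(We)_t}W=\div Z-e_t+\frac{\vartheta a}bP^2+C_1bQ^2+(\vartheta+C_1a)G.
\]

Half of the two square terms is at least $\kappa^{-1}\sqrt{C_1a}\,|PQ|$, which absorbs $t\mathcal L\rho\,PQ$ for large $C_1$. The other half absorbs $F(aP+bQ)$ at the cost of $C\kappa^2\rho F^2$. The terms in $\nabla'v$ have a nonnegative sum for large $C_1$. So the right side is at least
\[
\big(\rho\mu'-(\vartheta+3C_1\rho)\mu\big)v^2-C\kappa^2\rho F^2.
\]
Where $\rho\geqslant1/\Lambda$, we have $\rho\mu'\geqslant(\vartheta+4C_1\rho)\mu$. Where $\rho<1/\Lambda$, we have $|v|\leqslant C$. Since $\mu\geqslant c\Lambda^{2/3}$, the last display is at least $\rho v^2-\Lambda^C(1+\ell^2A^2)$.

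Multiply by $W$ and integrate over $\mathcal C$. The weight vanishes on $t=\rho$. The fluxes through $t=0$ and over $\Sigma$ are at most $\Lambda^C$. With \eqref{revH} we get $A^2\leqslant\Lambda^C(1+\ell^2A^2)$. Taking $C_0$ large gives $A\leqslant\Lambda^C$.

\smallskip\noindent\emph{Step 4: return to $u$.} Fix $x\in O$. Extend $w(x,\cdot)$ from $I_{\rho(x)}$ to $[-4,4]$ by constants. By \eqref{schauder} its $H^1$-norm is at most $\Lambda^C$. Expand it in the normalized Neumann eigenfunctions $e_j$ of $-\partial_t^2+\mu$, with eigenvalues $\tau_j^2\geqslant c\nu^2$. By the Cauchy--Schwarz inequality, the coefficients have $\ell^1$-norm at most $\Lambda^C$.

We also have $|e_j(0)|+|e_j'(0)|/\tau_j\leqslant\Lambda^C$. For $\tau_j\leqslant\nu$ this is Sobolev's inequality. For larger $\tau_j$ it follows from $(e_j'^2+(\tau_j^2-\mu)e_j^2)'=-\mu'e_j^2$. Hence $w(x,t)=\sum d_j^\pm E(t,\pm\tau_j)$ on $I_{\rho(x)}$, with $\sum|d_j^\pm|\leqslant\Lambda^C$. Injectivity of $\mathcal T$ gives $u(x,t)=\sum d_j^\pm e^{\pm i\tau_jt}$ there, and Lemma \ref{semi}(1) gives the claim for $u$. The same argument applies to $\nabla u$.
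\end{proof}

\subsection{Proof of Proposition \ref{UC}}
Apply Lemma \ref{cone} to time translates of $u$, and then use Lemma \ref{semi}(2). We obtain the following statement for $T_0\leqslant10D$.

\smallskip
$(*)$ \emph{Suppose that $[u]_{x,T_0-\max(\varrho,r),\nu}\leqslant B$ at the points of $M$ with $\varrho\leqslant r$ and at the points of $\partial M$ with $\varrho\leqslant4r$. Then the same holds, with $c\nu r$ and $\Lambda^CB$ in place of $\nu$ and $B$, at all points of $M$ with $\varrho\leqslant3r$.}

\smallskip
Put $r=\kappa^{-3/2}$. Let $\gamma:[0,L]\to M$ be a $\theta$-ray from $z$ to $y$. We may assume that $R^\theta(y)<T$. Take the unit speed $\hat g$-geodesic that enters $M$ at $z$ with tangential covector $d\theta(z)$, and let $p$ be its point at time $-20r$. Up to time $10r$ this geodesic is $C\ell$-close to $\gamma$, since $r\kappa\leqslant1$.

On $\partial M$, the function $\varrho^2-(20r+\theta-\theta(z))^2$ vanishes to first order at $z$. Within distance $O(r)$ of $z$, its coordinate Hessian is $2\hat g-2\,d\theta\otimes d\theta+o(1)>0$. So $\varrho\geqslant20r+\theta-\theta(z)$ there. In particular $\varrho>10r$ on $M$. Thus $(*)$ applies with radius $10r$ and $T_0=T-\theta(z)+20r$. If $L\leqslant9r$, this finishes the proof.

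Otherwise we have obtained, for $t=7r$, a bound on the ball $B(\gamma(t),r+\ell)$ up to time $T-\theta(z)-t-r-O(\ell)$. By \eqref{ray}, for $t\geqslant7r$ the ball $B(\gamma(t),5r)$ lies in the interior. Applying $(*)$ with center $\gamma(t)$ gives the corresponding bound for any $t'\in[t,t+r]$, with a further loss $O(\ell)$ in time. Continue up to $t=L-r$, and apply $(*)$ once more to reach $y$.

There are $O(\kappa^{3/2})$ steps. The total loss in time is less than $1/\Lambda$. The frequency threshold is multiplied by $(cr)^{C\kappa^{3/2}}\geqslant e^{-\kappa^{7/4}}$, and the bound by $\Lambda^{C\kappa^{3/2}}\leqslant e^{\kappa^4}$. \qed

\section{Localization of the mixed kernel}\label{kernel}

Fix a scale. For an even $\chi\in C_c^\infty(\mathbb R)$, let $U^\chi$ be the operator from $M_1$ to $M_2$ with kernel
\[
U^\chi(x,p)=\sum_j\chi(h\tilde\omega_j)\varphi_j(x)\tilde\varphi_j(p).
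\]
Our estimates are uniform for $\chi$ in bounded sets. By \eqref{weyl} and \eqref{data}, $|U^\chi(x,p)|\leqslant Ch^{-n}$. For $f$ compactly supported in the interior with $\|f\|_{C^2}\leqslant\Lambda^C$, the function $\Delta_2U^\chi f-U^\chi\Delta_1f$ is negligible. If $\chi(0)=1$, the integral of the kernel in either variable is $1$ up to a negligible error.

\begin{prop}\label{local}
Let $\epsilon>0$ be small, and let $x\in M_1$ or $p\in M_2$ have depth at most $5D$. If $\D(x,p)>4h\Lambda^\epsilon$, then $U^\chi(x,p)$ is negligible.
\end{prop}

\begin{proof}
Put $\tau=h\Lambda^\epsilon$. By \eqref{data} the two manifolds play symmetric roles. So we may assume that $R^\theta(x)>R^\theta(p)+4\tau$ for some admissible $\theta$. Set $T=R^\theta(p)+2\tau\leqslant7D$. Then $T-\theta(z)<d_1(x,z)-2/\Lambda$ for all $z\in\partial M$.

Let $\psi$ be an even Schwartz function with $\psi(0)=1$ and Fourier transform supported in $[-1,1]$. Let $\chi_0$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On $M_2$ consider the wave of size $\Lambda^C$ given by
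\[
u(\cdot,t)=\sum_j(\chi_0\psi)(\tilde\omega_j/\Lambda)\cos(\tilde\omega_jt)\,\varphi_j(x)\,\tilde\varphi_j.
\]
We estimate $[u]_{z,T-\theta(z),\Lambda}$ for $z\in\partial M$. By \eqref{data} and Lemma \ref{semi}(1), removing the tildes changes it by $O(1)$. Finite speed of propagation on $M_1$ gives
\[
\sum_j\psi(\omega_j/\Lambda)\cos(\omega_jt)\varphi_j(x)\varphi_j(z)=0\qquad\text{for }|t|<d_1(x,z)-1/\Lambda.
\]
So we may also replace $\chi_0$ by $\chi_0-1$. Only frequencies above $\Lambda$ remain, and the seminorm is at most $\Lambda^C$. Proposition \ref{UC} now gives $[u]_{p,\tau,\nu}\leqslant e^{2\kappa^4}$, where $\nu h\geqslant\Lambda^{\eta/4}$.

Define $\phi$ by $\hat\phi(\omega)=\chi(h\omega)/\psi(\omega/\Lambda)$. Then $U^\chi(x,p)=\int\phi(t)u(p,t)\,dt$. Choose $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, with $|\hat\zeta(\omega)|\leqslant Ce^{-|\omega|^{1/2}}$. The contribution of $(1-\zeta(t/\tau))\phi$ is negligible, because $\phi$ decays rapidly on the scale $h$. For $|\omega|\geqslant\nu$, the Fourier transform of $\zeta(t/\tau)\phi$ is $O(\exp(-c\Lambda^{\eta/8}))$. So its contribution is negligible too.
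\end{proof}

From now on we fix $\chi$ equal to $1$ near $0$ and write $U=U^\chi$. For $p\in M_2$ of depth in $[1/5,5D]$, choose $\Xi(p)\in M_1$ minimizing $\D(\cdot,p)$. Since the kernel has mass about $1$, we have $\D(\Xi(p),p)\lesssim h$. Proposition \ref{local} and Lemma \ref{geom}(2) give, for every cutoff $\chi'$ and every $N$,
\begin{equation}\label{decay}
|U^{\chi'}(x,p)|\lesssim h^{-n}\big(1+d_1(x,\Xi(p))/h\big)^{-N}.
\end{equation}
The same facts have three further consequences.
\begin{enumerate}[(a)]
\item Every point of $M_1$ of depth in $[1/4,4D]$ lies within $\tO(h)$ of the image of $\Xi$.
\item If one of $d_2(p,p')$ and $d_1(\Xi(p),\Xi(p'))$ is at most $\sigma\in[h,\Lambda^{-1/3}]$, then the other is $\tO(\sigma)$.
\item The maps $\Xi$ for two comparable scales differ by $\tO(h)$.
\end{enumerate}
For (c), note that a change of scale by a bounded factor only changes $\chi$. The resulting kernel has mass about $1$ and is concentrated near both points.

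\section{Approximations to isometries}\label{moments}

\subsection{Transplanted coordinates}
Let $x_0\in M_1$ have depth at least $d_0$. Work at the scale $s(x_0)=\min\{1,d_1(x_0,\partial M)\}$. Let $x=(x^1,\dots,x^n)$ be harmonic coordinates centered at $x_0$, on an interior ball of fixed radius. Before applying $U$ to a function on this ball, we multiply it by a fixed cutoff equal to $1$ near the center.

\begin{lemma}\label{chart}
For a small fixed $c>0$, the map $y=Ux$ is a diffeomorphism from an open subset of $M_2$ onto $\{|y|<c\}$. This subset contains all $p$ with $|x(\Xi(p))|<c/2$, and $|y-x\circ\Xi|\lesssim h$ on it. In the coordinates $x$ and $y$ we have $|g_1-g_2|\lesssim h^{2/3}$, and $g_2$ satisfies \eqref{interior}.
\end{lemma}

\begin{proof}
Let $V=\{p:|x(\Xi(p))|<2c\}$. By (b) and \eqref{decay}, for each $\epsilon>0$ the following hold on the $\Lambda^{-\epsilon}$-neighborhood of $V$: $|y-x\circ\Xi|\lesssim h$, and $\Delta_2y$ is negligible. Interpolation with \eqref{weyl} shows that $\Delta_2y$ is negligible in $C^m$. Thus $\|y\|_{C^2}\lesssim1$ near $V$.

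The functions $b^{ij}=U(x^ix^j)-y^iy^j$ are $\tO(h^2)$, and
\[
\Delta_2b^{ij}=2g_1^{ij}(y)-2\langle\nabla y^i,\nabla y^j\rangle_{g_2}+\tO(h).
\]
Testing against a bump of width $h^{2/3}$ gives $\langle\nabla y^i,\nabla y^j\rangle_{g_2}=g_1^{ij}(y)+\tO(h^{2/3})$. So $y$ is injective on balls of radius $h^{1/2}$ centered in $V$, and their images contain balls of comparable radius.

If $y(p)=y(p')$, then $d_2(p,p')\lesssim h$ by (b), and hence $p=p'$. Surjectivity onto $\{|y|<c\}$ follows from (a). The domain is now almost isometric to a fixed ball. Interior estimates bound $y$ in $C^{m,\alpha}$ after we decrease $c$.
\end{proof}

Put $B_{x_0}=\{|x|<c/4\}$ and $F_{x_0}=y^{-1}\circ x$. We identify the two coordinate balls by $F_{x_0}$. With $L_i=g_i^{ab}\partial_a\partial_b$, we then have
\begin{equation}\label{inter}
U1=1,\qquad Ux=y,\qquad L_2U=UL_1
\end{equation}
up to negligible errors, which we omit. Also \eqref{decay} holds with $|x-y|$ as the distance. Define the moments
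\[
a_j(y,\xi)=\frac1{j!}\,U\big[(\xi\cdot(x-y))^j\big](y).
\]
They are homogeneous polynomials in $\xi$, which we regard as functions on $T^*M_1$. We have $a_0=1$, $a_1=0$ and $|a_j|\lesssim h^j$. Fix $N\geqslant2$ with $(h/H)^N\leqslant H^m$. For $2\leqslant j\leqslant N+1$, put
\[
A_j=A_j(x_0)=H^{m-1}+\max_{j\leqslant i\leqslant N}H^{-i}\sup_{B_{x_0}}|a_i|,
\]
where an empty maximum is $0$. Then $A_2\lesssim\Lambda^{-\eta}$, and $H^{-i}|a_i|\lesssim H^m$ for each fixed $i>N$.

\begin{lemma}\label{smooth}
Let $y_0\in B_{x_0}$. Let $f$ be a polynomial in $z=(x-y_0)/H$ of bounded degree with bounded coefficients. On a ball $|z|\leqslant C$ we have:
\begin{enumerate}[(1)]
\item $|Uf|+|\nabla_zUf|\lesssim1$;
\item $|U^{\chi'}f-Uf|\lesssim H^m$ if $\chi'=1$ near $0$;
\item $H|\nabla a_j(y_0)|+H^2|\nabla^2a_j(y_0)|\lesssim\osc_{|z|\leqslant1}a_j+H^{m+j}$, with derivatives taken in $y$.
\end{enumerate}
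\end{lemma}

\subsection{The moment equations}
Write $\mathsf p_i=g_i^{ab}\xi_a\xi_b$ and $q=\mathsf p_1-\mathsf p_2$. The bracket $\{\mathsf p_1,a\}=\partial_\xi\mathsf p_1\cdot\partial_ya-\partial_y\mathsf p_1\cdot\partial_\xi a$ is twice the derivative of $a$ along the geodesic flow of $g_1$.

\begin{lemma}\label{killing}
On $\frac12B_{x_0}$, for $2\leqslant j\leqslant N$,
\[
|q|\lesssim HA_2,\qquad|\{\mathsf p_1,a_j\}|\lesssim H^j\big(A_{j+1}+\Lambda^{-\eta}A_2\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{inter} to $(\xi\cdot(x-y_0))^{j+1}/(j+1)!$, expand $g_1$ at $y_0$ by Taylor's formula, and evaluate at $y_0$. For $j\geqslant1$ this gives
\begin{equation}\label{hier}
\begin{split}
\{\mathsf p_1,a_j\}={}&-L_2a_{j+1}+\partial_\xi q\cdot\partial_ya_j+qa_{j-1}\\
&+\sum_{2\leqslant|\beta|\leqslant m-1}\frac1{\beta!}\,\partial_y^\beta\mathsf p_1\,\partial_\xi^\beta a_{j-1+|\beta|}+\tO(h^{m+j-1}).
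\end{split}
\end{equation}
Put $Q=H^{-1}\|q\|$ and $G_j=H^{-j}(\|\nabla a_j\|+H\|\nabla^2a_j\|)$, with supremum norms. In each inequality below, the ball on the left is slightly smaller than the ball on the right. Only boundedly many steps occur.

Lemma \ref{smooth}(3) gives $G_j\lesssim A_2/H$ and $G_{N+1}\lesssim H^{m-1}$. So \eqref{hier}, first for $j=1$ and then for $j\geqslant2$, yields
\begin{equation}\label{two}
Q\lesssim G_2+A_2,\qquad H^{-j}\|\{\mathsf p_1,a_j\}\|\lesssim G_{j+1}+(Q+H)A_2+H^{m-1}.
\end{equation}

After lowering indices, the principal part of $a\mapsto\{\mathsf p_1,a\}$ is $2v\cdot\partial_y$, acting on homogeneous polynomials in $v$. Its symbol is multiplication by a nonzero linear form, which is injective. The Calder\'on--Zygmund inequality therefore gives
\[
\|a_j\|_{C^\alpha}\leqslant C_\alpha\big(\|\{\mathsf p_1,a_j\}\|+\|a_j\|\big)\qquad\text{for all }\alpha<1.
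\]
By Lemma \ref{smooth}(3), $G_j\lesssim G_{j+1}+(Q+H)A_2+A_j$. Downward induction on $j$ gives
\[
G_j\lesssim(Q+H)A_2+A_j.
\]
Hence $Q\lesssim\Lambda^{-\eta}Q+A_2$. Iterating from $Q\leqslant C/H$, we get $Q\lesssim A_2$. Inserting these bounds in \eqref{two} finishes the proof.
\end{proof}

\begin{lemma}\label{compare}
Let $\bar x\in\frac12B_{x_0}\cap B_{x_0'}$, and mark the objects attached to $x_0'$ with a prime. At the scale $s(x_0)$,
\[
d_2(F_{x_0}\bar x,F_{x_0'}\bar x)\lesssim H^2A_2,\qquad|a_j'-a_j|(\bar x)\lesssim H^{j+1}A_2\quad(2\leqslant j\leqslant N).
\]
\end{lemma}

\begin{proof}
The two scales are comparable, so $U'=U^{\chi'}$ with $\chi'=1$ near $0$. Put $p=F_{x_0}\bar x$ and $p'=F_{x_0'}\bar x$. By (c), $p$ lies in the domain of $y'$. Write $x'=\Psi(x)$. The operator $U'-U$ factors through $\Delta_1$, and $\Psi$ is harmonic. So $y'=U\Psi$ near $p$, up to a negligible error. Taylor's formula and $a_1=0$ give $y'(p)=\Psi(\bar x)+\tO(H^2A_2)$. Since $y'(p')=\Psi(\bar x)$, the first claim follows.

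Next, $a_j'(\bar x,\xi')=U'f(p')$, where $f=(\xi'\cdot(\Psi-\Psi(\bar x)))^j/j!$. In the variable $z=(x-\bar x)/H$, the function $H^{-j}f$ is a polynomial plus $\tO(H^m(1+|z|)^C)$. The lowest term of this polynomial is $(\xi\cdot z)^j/j!$ with $\xi=D\Psi^{T}\xi'$, and its other coefficients are $O(H)$. By Lemma \ref{smooth}, replacing $U'$ by $U$ and $p'$ by $p$ changes $H^{-j}U'f(p')$ by $\tO(H^m+HA_2)$. Finally $Uf(p)=a_j(\bar x,\xi)+\tO(H^{j+1}A_2)$.
\end{proof}

\begin{prop}\label{small}
If $x_0$ has depth at least $\Lambda^{-m}$, then $A_2(x_0)\lesssim H^{m-1}$.
\end{prop}

\begin{proof}
Put $w(s)=H^{m-1}+d_0/s$. Let $\mathcal A_j=\sup A_j(x_0)/w(s(x_0))$, taken over all $x_0$ of depth at least $d_0$. These numbers are finite, and $\mathcal A_{N+1}\leqslant1$. It suffices to show that
\begin{equation}\label{Aj}
\mathcal A_j\lesssim S_j:=1+\mathcal A_{j+1}+\Lambda^{-\eta}\mathcal A_2\qquad(2\leqslant j\leqslant N).
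\end{equation}
Indeed, this gives $\mathcal A_2\lesssim1+\Lambda^{-\eta}\mathcal A_2$, and hence $\mathcal A_2\lesssim1$. Also $w(s)\leqslant2H^{m-1}$ for $s\geqslant\Lambda^{-m}$.

At points of depth at most $3d_0$ we have $H^{-j}|a_j|\lesssim1\lesssim w$. Let $\bar x$ have greater depth, and put $s=s(\bar x)$. Take a ray $\gamma$ to $\bar x$ with terminal velocity in the set $\mathcal V(\bar x)$ defined at scale $s$. Parametrize it by arclength in the unscaled metric. By \eqref{ray}, its part with $t\geqslant2d_0$ splits into $O(\log\Lambda)$ pieces, each contained in a ball $\frac12B_{x_i}$ with $s_i=s(x_i)\leqslant Cs$.

Follow the value of $a_j(\gamma,\dot\gamma^\flat)$, using on each piece the moments of its own ball. The initial value is $\tO((Hd_0)^j)$. By Lemmas \ref{killing} and \ref{compare}, the value changes by $\tO((Hs_i)^jw(s_i)S_j)$ along each piece and at each junction. The function $s^jw(s)$ is increasing. So the final value, in the chart centered at $\bar x$, is $\tO((Hs)^jw(s)S_j)$.

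By Lemma \ref{geom}(1), the same bound holds for all unit covectors at $\bar x$. By Lemma \ref{compare}, it holds for the moments of every ball containing $\bar x$. This proves \eqref{Aj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Return to the unscaled metrics, and consider centers of depth at least $\Lambda^{-m}$. By Proposition \ref{small} and Lemma \ref{killing}, each $F_{x_0}$ changes lengths on $\frac12B_{x_0}$ by a factor $1+\tO(H^m)$. It changes depths by a factor $1+o(1)$. By Lemma \ref{compare}, two such maps differ by $\tO(H^{m+1}s)$ on overlaps.

By Lemma \ref{chart} and (c), the sets $F_{x_0}(\frac18B_{x_0})$ cover all points of $M_2$ of depth at least $2\Lambda^{-m}$. If a point lies in two of the sets $F_{x_0}(\frac14B_{x_0})$, its two preimages are $\tO(hs)$-close by (c). They are therefore $\tO(H^{m+1}s)$-close by Lemma \ref{compare}.

By \eqref{loglip}, each $M_i$ carries a vector field with bounded $C^1$-norm that points uniformly inward. Its flow moves any path, by a distance $O(\Lambda^{-m})$, to depth at least $4\Lambda^{-m}$. It changes lengths by a factor $1+O(\Lambda^{-m})$.

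Move a shortest path in this way, and cut it into pieces whose lengths are small fixed multiples of the local scale, except possibly for the last piece. Map each piece by one of the $F_{x_0}$, or by an inverse if the path lies in $M_2$. The length errors and the gaps add up to $\tO(H^m)$. So the pairs $(x,F_{x_0}x)$ with $x\in\frac14B_{x_0}$ form a relation of distortion $\tO(H^m)$ between $O(\Lambda^{-m})$-dense subsets. Thus $d_{GH}(M_1,M_2)\lesssim H^m=\Lambda^{-m(1-\eta)}$. Since $\eta$ is arbitrary, the estimate follows.

The class is precompact in the $C^{1,\alpha}$-topology \cite[Section 3]{AKKLT}. Hence sufficiently Gromov--Hausdorff close members are diffeomorphic.
\end{proof}

\section{Optimality of the exponent}\label{opt}

We now prove Theorem \ref{lower}, with new notation. Fix $\gamma<1$ close to $1$, and put
\[
\Omega=1/\delta,\qquad N=\lceil|\log\delta|^{1/\gamma^2}\rceil,\qquad\epsilon=N^{-m-\eta/2}.
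\]
A quantity is \emph{tiny} if it is $O(\exp(-cN^\gamma))$ for some $c>0$. A tiny quantity times a power of $\Omega$ is still tiny. All cutoffs in this section belong to the Gevrey class of order $1/\gamma$.

\subsection{The metrics}
Fix a small $\beta>0$ and a smooth function $f>0$ on an interval $[0,L]$ with the following properties. It is constant near both ends, with $f(0)\neq f(L)$. It equals $1$ on two disjoint intervals $[r_i-5,r_i+5]$, $i=1,2$. The second lies in an interval $I_*\subset(0,L)$ disjoint from the first, and $f=\beta$ on a unit interval at each end of $I_*$. We call these two unit intervals the necks.

Let $a\geqslant0$ be a nonzero cutoff supported in $[-\frac1{10},\frac1{10}]$. On $[0,L]\times(\mathbb R/2\pi\mathbb Z)\times\mathbb T^{n-2}$, put $y=\theta+r/\sqrt3$ and
\begin{gather*}
g_\alpha=\varrho_\alpha(dr^2+d\theta^2)+g_{\mathbb T},\\
\varrho_\alpha=f^2+\epsilon a(r-r_1)\cos Ny+\epsilon a(r-r_2)\cos(Ny+\alpha).
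\end{gather*}
The \emph{background} is the metric with $\epsilon=0$. We shall compare $\alpha=0$ with $\alpha=\pi$, after a common perturbation near the boundary. All these metrics tend to the background in $C^m$ and are products near the boundary. Passing to the doubles shows that they satisfy the geometric requirements of Theorem \ref{lower}.

Let $Q_{\alpha,z}(u)=\int(|\nabla u|^2-z|u|^2)\,dV_{g_\alpha}$.

\begin{lemma}\label{torque}
If $z\leqslant\Omega^2$ is real, $\|u\|_{L^2}\leqslant1$ and $(\Delta_{g_\alpha}+z)u=0$ over $I_*$, then $(\partial_\alpha Q_{\alpha,z})(u)$ is tiny.
\end{lemma}

\begin{proof}
Separate the torus modes and the classes of $\theta$-frequencies modulo $N$. It suffices to treat $u=\sum_{l\in l_0+N\mathbb Z}u_l(r)e^{il\theta}$ solving
\[
u_{rr}+u_{\theta\theta}+\omega^2\varrho_\alpha u=0,
\]
where $\omega^2\leqslant\Omega^2$ is real and possibly negative. We must bound $\omega^2\int\partial_\alpha\varrho_\alpha|u|^2$.

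The current $j_l=\operatorname{Im}(\bar u_lu_l')$ takes constant values $j_l^-$ and $j_l^+$ to the left and right of the corrugation in $I_*$. Multiplying the equation by $\bar u$ gives $\sum j_l^+=\sum j_l^-$. Multiplying it by $\bar u_\theta$ gives
\[
N\omega^2\int\partial_\alpha\varrho_\alpha|u|^2=4\pi\sum l\,(j_l^+-j_l^-).
\]
Call $l$ \emph{open} if $|l|<N/4$ or $l^2<4\beta^2\omega^2$. Any other mode is evanescent in the necks, so $|j_l^\pm|\leqslant Ce^{-c|l|}$. It remains to show that $j_l^+-j_l^-$ is tiny for each open $l$. If $\omega^2\leqslant(N/8\beta)^2$, at most one mode is open, and this follows from $\sum j_l^+=\sum j_l^-$. In the other cases we work near $r_2$, where $f=1$. Write $q=\epsilon a(r-r_2)\cos(Ny+\alpha)$.

\smallskip\noindent\emph{Case 1: $N/(8\beta)<\omega\leqslant N^{5/2}$.} Write $u=\sum v_l(r)e^{ily}$. The equation becomes $Pv=\omega^2qv$, where $P$ acts on $v_l$ with symbol
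\[
P_l(\sigma)=(\sigma+l/\sqrt3)^2+l^2-\omega^2.
\]
Its real roots are $\sigma=\frac{2\omega}{\sqrt3}\cos(\phi+\frac\pi6)$, where $\omega\sin\phi=l$. At such a root,
\[
\sin3\phi=S(\sigma):=-T_3\big(\sqrt3\sigma/2\omega\big),\qquad T_3(x)=4x^3-3x.
\]
The two angles $\phi$ and $\pi-\phi$ give the same value of $\sin3\phi$. So $S$ takes the same value at both roots of $P_l$. This is the reason for the slope $1/\sqrt3$.

Fix an open $l_*$, and take a small angle $\phi_*$ with $l_*<\omega\sin\phi_*<l_*+N$. The set $\Sigma=\{S>\sin3\phi_*\}$ has three boundary points $\sigma_i$, within $C\beta\omega$ of $-\omega$, $0$ and $\omega$. As $\phi_*$ varies, they move at speed comparable to $\omega$. Real roots near them have $\phi$ near a multiple of $\pi/3$. So only boundedly many lie in an interval of length $N$, and the second root of the same $P_l$ is at distance at least $c\omega$. Nonreal roots are at distance at least $c\omega$ from the $\sigma_i$.

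We can therefore choose $\phi_*$ so that all roots are at distance at least $2c'N$ from the $\sigma_i$. Then
\begin{equation}\label{gap}
|P_l(\sigma)|\geqslant cN\omega\qquad\text{for all }l\text{ and all }\sigma\in\mathcal G=\textstyle\bigcup_i[\sigma_i-c'N,\sigma_i+c'N].
\end{equation}

We use the following estimate. Let $\zeta_1$ be a cutoff supported away from the corrugation, and let both roots of $P_l$ be at distance at least $R$ from $\sigma\in\mathbb R$. Then
\begin{equation}\label{ibp}
|\widehat{\zeta_1v_l}(\sigma)|\leqslant Ce^{-cR^\gamma}\|v_l\|_{L^2}.
\end{equation}
Indeed, $k_l=e^{-i\sigma r}v_l$ satisfies $k_l=c_1k_l'+c_2k_l''$ with $|c_1|\leqslant2/R$ and $|c_2|\leqslant R^{-2}$. Integrate by parts about $cR^\gamma$ times.

Let $\zeta$ be a cutoff equal to $1$ on $[r_2-3,r_2+3]$ and supported in $[r_2-4,r_2+4]$. Then $(P-\omega^2q)\zeta v=[P,\zeta]v$. By \eqref{ibp}, the Fourier transform of the right side is tiny on $\mathcal G$. Consider the weight $\mathfrak w(\sigma)=\exp(c\dist(\sigma,\mathcal G^c)^\gamma)$ with $c$ small. Multiplication by $q$ has norm $O(\epsilon)$ on the corresponding weighted $L^2$ space. So \eqref{gap} gives
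\[
\|\mathfrak w\,\widehat{\zeta v}\|\leqslant C+C\epsilon\omega N^{-1}\|\mathfrak w\,\widehat{\zeta v}\|.
\]
Since $\epsilon\omega/N\leqslant N^{-1/2}$, the transform $\widehat{\zeta v}$ is tiny within $c'N/2$ of the $\sigma_i$.

Let $\chi$ be the indicator function of $\Sigma$, mollified by a cutoff of width $c'N/4$. It follows that $[\chi(D_r),q]\zeta v$ is tiny. The kernel of $\chi(D_r)$ is tiny at any fixed distance from the diagonal. Hence $v'=\chi(D_r)\zeta v$ solves the equation on $[r_2-2,r_2+2]$ up to a tiny error. Its total currents on the two sides therefore differ by a tiny amount.

Let $e_l\in\{0,1\}$ be the common value of $1_\Sigma$ at the real parts of the roots of $P_l$. These roots are at distance at least $cN$ from $\supp(\chi-e_l)$. By \eqref{ibp}, near $r=r_2\pm1$ the sequence $(v_l'-e_lv_l)_l$ is tiny in $H^1$. Thus $\sum e_l(j_l^+-j_l^-)$ is tiny. For open $l$, we have $e_l=1$ exactly when $l>l_*$. Varying $l_*$ and using $\sum j_l^+=\sum j_l^-$ proves the claim.

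\smallskip\noindent\emph{Case 2: $\omega>N^{5/2}$.} For an open $l$, put $\xi=\omega^{-1}(\pm\sqrt{\omega^2-l^2},l)$. We seek an approximate solution $\tilde u=\exp(i\omega(\xi\cdot(r,\theta)+S))$. In the flat metric,
\[
(\Delta+\omega^2(1+q))\tilde u=\omega^2\big(q-2\xi\cdot\nabla S+\tfrac i\omega\Delta S-\nabla S\cdot\nabla S\big)\tilde u.
\]
For a small $c>0$, the functions $F=\sum_jF_j(r)e^{ijNy}$ with finite norm
\[
\sum_je^{|j|}\Big(\int e^{c|\sigma|^\gamma}|\hat F_j(\sigma)|\,d\sigma+\sup_re^{c(N\dist(r,\,r_2+\supp a))^\gamma}|F_j(r)|\Big)
\]
form a Banach algebra, in which $q$ has norm $O(\epsilon)$.

The function $e^{i\sigma r+ijNy}$ has frequency $k=(\sigma+jN/\sqrt3,jN)$. Let $\Pi$ be the multiplier $1_{|j|\leqslant N}\chi(\sigma/N)$, where $\chi$ is a cutoff equal to $1$ near $0$ and supported in $[-\frac1{10},\frac1{10}]$. Let $\mathcal R$ be $\Pi$ times the multiplier $k/(2\xi\cdot k+k\cdot k/\omega)$.

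For $|j|\leqslant N$ this last symbol is holomorphic and uniformly bounded on $|\sigma|<N/5$. For $j\neq0$, use $|\xi\cdot k|\geqslant c|j|N$ and $|k|^2/\omega=o(|j|N)$. For $j=0$, the factor $\sigma$ cancels. So the components of $\mathcal R$ have bounded symbols and convolution kernels $O(Ne^{-2c|Nr|^\gamma})$. Hence $\mathcal R$ is bounded on the algebra.

Solve $F=q-\mathcal RF\cdot\mathcal RF$ by contraction, and define $S$ by $\nabla S=\mathcal RF$. The bracket above equals $(1-\Pi)F$, which is tiny. Moreover $\nabla S=O(\epsilon)$, and $\nabla S$ is tiny for $|r-r_2|\geqslant1/2$. Normalize $S$ to be tiny near $r_2-1$.

The current of $\tilde u$ is $\omega\int(\xi_1+\operatorname{Re}S_r)|\tilde u|^2d\theta$. Its $r$-derivative is tiny relative to its absolute value. So $\tilde u$ is bounded in $L^2(d\theta)$. Up to tiny errors, it is the plane wave $e^{i\omega\xi\cdot(r,\theta)}$ on the left, and a unimodular multiple of it on the right. The Wronskian of $u$ with $\bar{\tilde u}$ is conserved up to a tiny error. Hence each of the two plane waves in $u_l$ has the same modulus on both sides, up to a tiny error. This proves the claim.
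\end{proof}

\subsection{Separating the eigenvalues}
Individual eigenfunctions are unstable when eigenvalues nearly coincide. We remove this difficulty by a small perturbation. Near the boundary the metric is $dt^2+g_{\partial M}$. For a function $b$ supported in the interior of this collar, replace it by
\[
(1+b)^{3-n}dt^2+(1+b)g_{\partial M}.
\]
The volume density becomes $1+b$, and the energy density becomes $(1+b)^{n-2}u_t^2+|\nabla_{\partial M}u|^2$. Lemma \ref{torque} is unaffected.

\begin{lemma}\label{split}
There are $w=\Omega^{-C}$ and a function $b$ with $\|b\|_{C^m}\leqslant\Omega^{-1}$ such that, for $\alpha\in\{0,\pi\}$ and each $i\leqslant\Omega$, one of the following holds. Either $|\lambda_i-\lambda_j|>w$ for all $j\neq i$, or every normalized eigenfunction for $\lambda_i$ has $C^2(\partial M)$-norm at most $\Omega^{-2}$.
\end{lemma}

\begin{proof}
Normalized combinations of eigenfunctions with index $O(\Omega)$ have $C^{2,1/2}$-norm at most $\Omega^{C_0}$. Take an $\Omega^{-C_1}$-net $X$ in $\partial M$ with $O(\Omega^{nC_1})$ points. By interpolation, for large $C_1$ the second alternative holds as soon as these eigenfunctions are at most $\Omega^{-C_1}$ on $X$.

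Let $\ell=\Omega^{-C_2}$, with $C_2$ large. For $x\in X$, choose a bump $\beta_x\geqslant0$ of integral $1$, supported in the interior within distance $\ell$ of $x$, with $\|\beta_x\|_{C^m}\leqslant C\ell^{-n-m}$. Put $b=\sum v_x\beta_x$, where the $v_x$ are independent and uniform on $[0,\tau]$, and $\tau=\ell^{n+m+1}$. Set $w=\tau\ell$. The exponents $C$ below do not depend on $C_2$.

Fix all variables except $v=v_x$. On $\supp\beta_x$, the combinations $u$ above satisfy $u=u(x)+O(\ell\Omega^C)$ and $u_t=O(\ell\Omega^C)$. The family is analytic in $v$. So, for almost every $v$ and every normalized eigenfunction $\varphi$ for $\lambda_i$,
\[
-\partial_v\lambda_i=\lambda_i\varphi(x)^2+O(\ell\Omega^C).
\]
Apply the min-max principle to the combinations of the first $i+1$ eigenfunctions that vanish at $x$. For all $v,v'\in[0,\tau]$ this gives
\[
\lambda_i(v')\leqslant\lambda_{i+1}(v)+\tau\ell^2\Omega^C\leqslant\lambda_{i+1}(v)+w.
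\]
So if the first alternative fails at $v$, then $\lambda_i(v)$ is within $2w$ of $\max\lambda_i$ or of $\min\lambda_i$. The integral of $\partial_v\lambda_i$ over the preimage of these two intervals has absolute value at most $4w$.

We have $\lambda_i\geqslant c$ for $i\geqslant2$, and $\lambda_1$ is isolated. Therefore the expectation of $\sup_\varphi\varphi(x)^2$, on the event that the first alternative fails, is at most $\ell\Omega^C$. Sum over $i$, $x$ and $\alpha$, and take $C_2$ large.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
Let $M_1,M_2$ be the manifolds with $\alpha=0,\pi$ and with the perturbation of Lemma \ref{split}.

\smallskip\noindent\emph{The data are $\delta$-close.} Along an analytic eigenvalue branch, $\partial_\alpha\lambda=(\partial_\alpha Q_{\alpha,\lambda})(\varphi)$. By Lemma \ref{torque}, the eigenvalues below $\Omega^2/2$ vary by a tiny amount for $\alpha\in[0,\pi]$. These include all those with index $O(\Omega)$.

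Fix $i\leqslant\Omega$. If $\lambda_i$ is within $w/2$ of another eigenvalue of $M_1$, then the second alternative of Lemma \ref{split} holds on both manifolds. The two traces then differ by at most $2\Omega^{-2}$.

Otherwise consider the Neumann-to-Dirichlet map $\mathcal N_\alpha(z)$, and a real function $F$ of unit norm in $L^2(\partial M)$. For real $z$ off the spectrum,
\[
\partial_\alpha\langle\mathcal N_\alpha(z)F,F\rangle=-(\partial_\alpha Q_{\alpha,z})(u^F),
\]
where $u^F$ is the solution with Neumann data $F$. Hence the function
\[
(z-\lambda_i)(z-\tilde\lambda_i)\big\langle(\mathcal N_0(z)-\mathcal N_\pi(z))F,F\big\rangle
\]
is tiny on $[\lambda_i+w/8,\lambda_i+w/4]$. It is holomorphic and bounded by $\Omega^C$ on the disc $|z-\lambda_i|\leqslant w/4$. By the two-constants theorem it is tiny on the circle $|z-\lambda_i|=w/8$. Taking residues shows that $\langle\varphi_i,F\rangle^2-\langle\tilde\varphi_i,F\rangle^2$ is tiny, uniformly in $F$. So for one choice of sign, $\varphi_i\pm\tilde\varphi_i$ is tiny in $L^2(\partial M)$. By interpolation it is tiny in $C^2(\partial M)$.

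\smallskip\noindent\emph{The manifolds are far apart.} Suppose that along a sequence $\delta\to0$ there are $o(\epsilon)$-isometries $\Psi:M_1\to M_2$. A subsequence converges to an isometry of the background. This isometry preserves each boundary component, and hence $r$. Since $f$ is not constant, it has the form $\theta\mapsto\pm\theta+\text{const}$ times an isometry of the torus. We may assume that the latter is the identity.

Consider the four flat bands $|r-r_i\pm\frac12|<\frac14$. A map of a Euclidean ball that distorts distances by $o(\epsilon)$ is $o(\epsilon)$-close to a rigid motion. Compatibility with the periods determines the linear part. So on each band, $\Psi$ is $o(\epsilon)$-close to the map $\theta\mapsto\pm\theta$ followed by a translation.

The four translations agree up to $O(\sqrt\epsilon)=o(1/N)$. Indeed, $\Psi$ preserves the background distances between slices $r=\text{const}$ up to $O(\epsilon)$, so the $r$-components agree up to $O(\epsilon)$. A path between two slices with transverse displacement $\Delta$ exceeds their distance by at least $c\Delta^2$, which bounds the other components.

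For $p,p'$ in the two bands next to $r_i$, with the positions used below,
\[
d(p,p')=|p-p'|+\frac\epsilon2\int_{[p,p']}a(r-r_i)\cos(Ny+\alpha_i)\,ds+o(\epsilon),
\]
where $\alpha_1=0$ and $\alpha_2=\alpha$. This holds because a shortest path stays within $O(\sqrt\epsilon)$ of the straight segment.

Take $p,p'$ at $r=r_i\pm\frac12$ on the line $y=y_0$, with equal torus coordinates, and let $y_0$ vary. In $M_1$ their distance is $\text{const}+c\epsilon\cos Ny_0+o(\epsilon)$, with $c>0$ independent of $i$. If $\Psi$ reverses $\theta$, the image segment crosses the stripes transversally. Its integral is then $o(1)$, which is a contradiction. Otherwise the image distances for $i=1,2$ are
\[
\text{const}+c\epsilon\cos(Ny_0+\phi)+o(\epsilon)\quad\text{and}\quad\text{const}-c\epsilon\cos(Ny_0+\phi)+o(\epsilon),
\]
with the same $\phi$. Adding the two cases gives $2c\epsilon\cos Ny_0=\text{const}+o(\epsilon)$, again a contradiction.

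Thus $d_{GH}(M_1,M_2)\geqslant c\epsilon$. This exceeds $|\log\delta|^{-m-\eta}$ when $\gamma$ is close enough to $1$. \qed

\section{Technical lemmas}\label{tech}

\begin{proof}[Proof of Lemma \ref{geom}]
By \eqref{loglip}, the Christoffel symbols satisfy $|\Gamma(x)-\Gamma(x')|\leqslant C\kappa^2(|x-x'|+\Lambda^{-1})$. For two geodesics, apply Gronwall's inequality to $\kappa(|x-x'|+\Lambda^{-1})+|\dot x-\dot x'|$, passing through boundedly many charts. It shows that initial data at distance $\tau\geqslant\Lambda^{-1}$ remain $\tO(\tau)$-close for bounded times.

For $z$ in a boundary chart, let $\beta_z$ be a $C^2$ function equal to $c|\cdot-z|^2$ near $z$, and bounded below by a positive constant elsewhere. Take $c$ so small that $2\beta_z$ is admissible.

(1) Let $z_0$ be a boundary point nearest to $y$, and let $z_1$ range over a small fixed coordinate ball around $z_0$. A $\beta_{z_1}$-ray to $y$ starts at a point $z$ with $\beta_{z_1}(z)\leqslant\beta_{z_1}(z_0)$. So $z$ lies where $\beta_{z_1}$ is quadratic, and $z_1$ is a Lipschitz function of the initial data of the ray.

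If two such rays have $\tau$-close terminal velocities, follow them backward until the first reaches the boundary. By \eqref{ray}, the other is then within $\tO(\tau)$ of its starting point. So the two points $z_1$ are $\tO(\tau)$-close. A maximal $\tau$-separated subset of $\mathcal V(y)$ therefore has $\gtrsim\tau^{1-n}$ elements. Hence the $\tau$-neighborhood of $\mathcal V(y)$ in the unit sphere has measure $\gtrsim1$.

Normalize $\max|P|=1$, and put $\tau=\max\{\sup_{\mathcal V(y)}|P|,\Lambda^{-1}\}$. On this neighborhood $|P|\leqslant C\tau$. By the Remez inequality \cite{BG}, the set where $|P|\leqslant C\tau$ has measure at most $C\tau^{1/\deg P}$. So $\tau\gtrsim1$.

(2) Let $v\in\mathcal V(y)$ be the terminal velocity of a $\theta$-ray from $z$, and put $\theta'=\theta+\beta_z$. The same path is a $\theta'$-ray, and $R^{\theta'}(y)=R^\theta(y)$. Take a $\theta'$-ray to $y'$, starting at $z'$ and ending with velocity $v'$. Then
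\[
\beta_z(z')\leqslant R^{\theta'}(y')-R^\theta(y')\leqslant2\sigma.
\]
So the initial data and the lengths of the two rays are $O(\sqrt\sigma)$-close. Hence $|y-y'|+|v-v'|\lesssim\sqrt\sigma$ in a chart.

Varying the last part of the first ray gives
\[
R^{\theta'}(y')-R^{\theta'}(y)\leqslant\langle v,y'-y\rangle+C|y'-y|^{3/2}.
\]
The second ray gives the same inequality with the points interchanged. Therefore $|\langle v,y'-y\rangle|\lesssim\sigma+\sigma^{1/4}|y'-y|$ for all $v\in\mathcal V(y)$. Now apply (1) in degree one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{semi}]
(1) The first claim is immediate. Let $f$ be a test measure on $I_T$, and slit the plane along the real rays $|\tau|\geqslant\nu$. The function $\log|\hat f(\tau)|-T\operatorname{Re}\sqrt{\nu^2-\tau^2}$ is subharmonic and bounded above there, and it is nonpositive on the slits. So it is nonpositive, and $|\hat f|\leqslant e^{\nu T}$ on $\mathbb R$. Bernstein's inequality gives the last claim.

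(2) We use cutoffs of Ehrenpreis type. Convolve $1_{[0,r]}$ with one normalized indicator of length $r/2$ and with $N=\lfloor\nu r/30\rfloor$ normalized indicators of length $r/(2N)$. The result $\chi$ is supported in an interval of length $2r$, and its translates $\chi_i$ by multiples of $r$ sum to $1$. Moreover
\[
\|\hat\chi\|_{L^1}\leqslant C,\qquad\int_{|\tau|\geqslant\nu/2}|\hat\chi|\leqslant Ce^{-N}.
\]
Let $f$ be a test measure for $[\,\cdot\,]_{I_T,c\nu r}$, with $c$ small. By (1), for $|\tau|\geqslant\nu$ we have $|\widehat{\chi_if}(\tau)|\leqslant C+Ce^{-N+c\nu rT}\leqslant C$. Summing over the $O(1/r)$ relevant indices proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{smooth}]
In the variable $z$, replace the coefficients of $H^2L_i$ by their Taylor polynomials of degree $m-1$, and call the result $L_i^0$. By \eqref{interior}, the coefficients change by $\tO(H^m(1+|z|)^m)$. By \eqref{decay}, each $U^{\chi'}$ maps functions bounded by $(1+|z|)^C$ to functions that are $\tO(1)$ on bounded sets.

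Put $u_i=U((L_1^0)^if)$. By \eqref{inter}, $H^2L_2u_i=u_{i+1}+\tO(H^m)$. So $\|u_i\|_{W^{2,p}}\lesssim1$ for every $p<\infty$, which proves (1). It also follows that $L_2^0u_i=u_{i+1}+\tO(H^m)$ in $L^p$.

We claim that for every $l$, on any fixed ball,
\[
u_i=S_i+R_i,\qquad\|S_i\|_{W^{2l,p}}\lesssim1,\qquad\|R_i\|_{W^{2,p}}\lesssim H^m.
\]
For $l=1$ take $R_i=0$. Given the decomposition of $u_{i+1}$, let $R_i$ solve $L_2^0R_i=L_2^0u_i-S_{i+1}$ with zero Dirichlet data. Then $L_2^0(u_i-R_i)=S_{i+1}$, and interior regularity gives the claim for $l+1$.

The coefficients of $H^{-j}a_j$ are sums of functions $Uf$ multiplied by monomials in $z$. So they have the same decomposition. Subtract the value at $y_0$, and interpolate between the $L^p$-norm and the $W^{2l,p}$-norm of the smooth part. Since $l$ is arbitrary, the $W^{2,p}$-norm of the difference is $\tO(H^{-j}\osc a_j+H^m)$. Its $C^{2,1/2}$-norm is at most $\Lambda^C$. Interpolating again, with $p$ arbitrarily large, proves (3).

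For (2), let $\chi_1$ vanish near $0$, and put $\chi_2(\tau)=-\chi_1(\tau)/\tau^2$. Then
\[
U^{\chi_1}f=U^{\chi_2}(h^2L_1f)=(h/H)^2U^{\chi_2}(L_1^0f)+\tO(H^m),
\]
up to negligible errors. Start from $\chi_1=\chi'-\chi$ and iterate $N$ times.
\end{proof}

\end{document}
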